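\documentclass{llncs}
\usepackage{amssymb,amsmath}

\newcommand{\val}{\mathsf{val}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\mass}[1]{\langle #1\rangle}
\newcommand{\Exc}{\mathsf{Exc}}
\newcommand{\Ret}{\mathsf{Ret}}
\newcommand{\Fwd}{\mathsf{Fwd}}
\newcommand{\eps}{\varepsilon}
\newcommand{\head}[1]{\smallskip\noindent{\bf #1}}
\newcommand{\subhead}[1]{\smallskip\noindent{\em #1}}

\begin{document}

\title{Quantitative Safety Analysis of Partially-observable Markov Decision Processes is EXPTIME-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We determine the complexity of approximating the optimal probability of a safety objective in a partially-observable Markov decision process (POMDP). The problem is EXPTIME-complete, so it is no harder than deciding whether this probability is~1. The upper bound comes from a new planning algorithm. It approximates the value of any $n$-state POMDP with discount factor $1-\gamma$ within $\eps$ in time $(\log(4/\gamma)/\eps)^{\poly(n)}$ times a polynomial in the input size. For fixed $n$ this is polylogarithmic in the horizon $1/\gamma$. As a consequence, private-coin interactive proofs with a logarithmic-space verifier recognize exactly EXPTIME, which closes the gap left by Condon and Lipton in 1989.
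\end{abstract}

\section{Introduction}

\noindent{\bf Partially-observable MDPs.}
In a \emph{partially-observable Markov decision process} (POMDP), a controller steers a finite probabilistic system whose state it cannot see. It chooses each action from the observations received so far. The most basic requirement on such a controller is \emph{safety}: the system should stay in a given set of states forever. The \emph{safety value} is the largest probability with which this can be achieved.

\head{Qualitative and quantitative analysis.}
Chatterjee, Doyen and Henzinger~\cite{CDH} settled the complexity of deciding whether an objective can be met with probability~1, or with positive probability. For safety, both questions are EXPTIME-complete. They confined themselves to these questions because the quantitative ones are undecidable: values cannot be compared with a threshold~\cite{Paz}, and reachability values cannot even be approximated~\cite{MHC}.

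Safety values, however, can be approximated~\cite{BBBFV}, and the cost of doing so has been open. The reduction of~\cite{CDH} gives EXPTIME-hardness. In the other direction, a doubly exponential number of steps may matter, and value iteration on a grid of beliefs then takes doubly exponential time.

\head{Interactive proofs.}
The same gap has a longer history in complexity theory. To the prover, a logarithmic-space verifier with private coins is a POMDP of polynomial size. Such verifiers recognize every language in EXPTIME~\cite{Con91,DS}, while the upper bound of Condon and Lipton~\cite{CL} is alternating doubly exponential time; see~\cite{Con93} for both bounds.

\head{Contribution.}
Our results make no assumption on the transitions or the observations.
\begin{enumerate}
\item The value of an $n$-state POMDP with discount factor $1-\gamma$ can be approximated within $\eps$ in time $(\log(4/\gamma)/\eps)^{\poly(n)}$ times a polynomial in the input size (Theorem~\ref{thm:disc}).
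\item Approximating the safety value is EXPTIME-complete (Theorem~\ref{thm:safe}). The upper bound holds even for $\eps$ given in binary.
\item $\mathrm{IP}(\text{log-space})=\mathrm{EXPTIME}$ (Theorem~\ref{thm:ip}).
\end{enumerate}

The algorithm solves a relaxation in which the controller receives a little extra information. This makes the problem so smooth that a linear program over low-degree moments solves it almost exactly. The difficulty is to show that the extra information is worth little, although it is handed out about $1/\gamma$ times. We add it only in directions that can be written as combinations of real strategies with small negative coefficients. Our main technical result, Proposition~\ref{prop:sim}, shows that over a long run these coefficients grow only by a factor that is polylogarithmic in the horizon. The exponents are large, and we make no claim of practicality.

\head{Related work.}
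Recent approximation algorithms treat restricted classes, such as observable~\cite{GMR}, posterior-deterministic~\cite{FGKPV} and revealing~\cite{ACL} POMDPs. The closest precedent for Proposition~\ref{prop:sim} is the coin problem: branching programs of constant width amplify a bias only by a factor polylogarithmic in their length~\cite{BV,Ste}. That setting has neither observations nor control.

We borrow several ideas. Splitting onto a grid is Lovejoy's upper bound~\cite{Lov}. Moment constraints come from approximate linear programming~\cite{SS}. Smoothing by a random perturbation is in the spirit of Krylov~\cite{Kry}. Our bases are updated like barycentric spanners~\cite{AK}. The simulation uses Bernoulli factories~\cite{KO}, and it ends with an extrapolation to zero noise, as in quantum error mitigation~\cite{TBG}.

\section{Definitions}\label{sec:def}

\noindent{\em POMDPs and values.}
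A POMDP has states $1,\dots,n$ with $n\ge2$, an initial state $q_0$, a finite set of actions, rational transition probabilities, and a partition of the states into observations. Strategies may randomize, and they see only past actions and observations. The safety value is the supremum of the probability of never leaving a given set of states. Given rewards $\mathit{rw}(q,a)\in[0,1]$ and $\gamma\in(0,1)$, the discounted value $\val_\gamma$ is the supremum of $\mathbb E\sum_{t\ge0}\gamma(1-\gamma)^t\mathit{rw}(q_t,a_t)$.

\subhead{Instruments.}
An \emph{instrument} is a family $\nu=(\nu_o)$ of nonnegative $n\times n$ matrices whose sum is stochastic. Every \emph{outcome} $o$ has a status: running, won or lost. Infinite families are allowed, and sums are then integrals. The \emph{mass} $\mass M$ of a matrix is the sum of its entries divided by $n$. Inequalities and $|M|$ are entrywise.

The number $\val_\gamma$ is the optimal winning probability in a game where every action ends the game with probability $\gamma$, and then wins it with probability $\mathit{rw}(q,a)$. An action is thus an instrument with at most $n+2$ outcomes. We mix each action, with weight $\eps\gamma/4$, with the instrument whose entries are all equal. This changes the value by at most $\eps/4$. From now on all entries of actions are at least $p_0=\eps\gamma/(4n(n+2))$.

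\subhead{Genuine instruments.}
An instrument is \emph{genuine} if a strategy realizes it. That is, the strategy stops almost surely (possibly at once), it announces an outcome with the correct status, and $\nu_o(q,q')$ is the probability that it announces $o$ in state $q'$ when started in $q$. Genuine instruments are closed under mixtures, adaptive composition, and randomized renaming of outcomes. Renaming always respects the status.

For a signed family $\zeta$ and a nonnegative family $\beta$, we write $\zeta\prec\beta$ if
\[
\zeta=t(\nu^1-\nu^2)\quad\text{for some $t\ge0$ and genuine $\nu^1,\nu^2$ with $t\nu^1,t\nu^2\le\beta$.}
\]
Families are extended by zero, so $\beta$ may have more outcomes than $\zeta$. The relation is preserved by sums and by renaming. An instrument $\nu$ is \emph{$\delta$-genuine} if $\nu-\nu^0\prec\delta\nu$ for some genuine $\nu^0$. This implies $|\nu-\nu^0|\le\delta\nu$, but it is much stronger.

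\begin{lemma}\label{lem:calc}
Let $\delta,\delta'\le1$, and let $\nu$ be $\delta'$-genuine.
\begin{enumerate}
\item[(a)] Follow every outcome by a $\delta$-genuine instrument $\rho$, which may depend on the outcome. Then $\zeta\prec\beta$ implies $\zeta\rho\prec(1+7\delta)\beta\rho$, and $\nu\rho$ is $(\delta'+13\delta)$-genuine.
\item[(b)] Let $\psi(o,o')$ be a signed kernel that respects the status, with $\sum_{o'}\psi(o,o')=0$ and $\sum_{o'}|\psi(o,o')|\le\alpha$. Put $(\psi\nu)_{o'}=\sum_o\psi(o,o')\nu_o$. Then $\psi\nu\prec4(|\psi|\nu+\alpha\nu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) After padding with $\rho^0$ we can write $\rho=\rho^0+\delta(\rho^1-\rho^2)$ with genuine $\rho^1,\rho^2\le3\rho$. Now expand $\zeta\rho$ and $\nu\rho-\nu^0\rho^0=(\nu-\nu^0)\rho+\nu^0(\rho-\rho^0)$.

(b) If $\nu$ is genuine, rename $o$ to $o'$ with probability $\psi^{\pm}(o,o')/\alpha$, and keep $o$ otherwise. The two resulting instruments differ by $\psi\nu/\alpha$. In general, apply this to the three terms of $\nu=\nu^0+t\nu^1-t\nu^2$. \qed
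\end{proof}

\noindent{\em Orders of magnitude.}
Let $N=\lceil2^{n^C}\log(1/p_0)\rceil$ and $\kappa=N^{-3}$, and let $T$ be the least power of two above $N(2^n/p_0)^{5n}$. We use three conventions.
\begin{itemize}
\item The notation $O(\cdot)$ hides factors $2^{\poly(n)}$.
\item A quantity is \emph{moderate} if it is at most $N^{\poly(n)}$. The letter $L$ denotes a moderate quantity that may grow from one occurrence to the next. It never depends on the parameters $\delta$ and $D$ used below.
\item A quantity is \emph{negligible} if it is at most $2^{-N/O(1)}$.
\end{itemize}
The constant $C$ is chosen after all these polynomials. Hence $O(1)$ is far below $N$, and a negligible number stays negligible when we multiply it by $T^{\poly(n)}$ or take its square root.

\subhead{Negligible errors.}
We count as genuine any instrument that lies at negligible distance from a genuine one and ends the game with probability at least $p_0/8$ from every state. A strategy calls such instruments at most $8/p_0$ times in expectation. So whatever it realizes is again at negligible distance from a genuine instrument.

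We use this convention once for each of the $n$ levels of the algorithm. It turns a relation $\nu-\nu^0\prec\delta\beta$ that holds up to a negligible error into an exact one, at the cost of a constant factor in $\delta$. To do so, mix $\nu^1$ and $\nu^2$ with $\nu^0$, remove their negligible excess over the bound, rescale their rows, and solve for $\nu^0$.

\section{Simulation of Almost Genuine Instruments}\label{sec:sim}

By Lemma~\ref{lem:calc}, a run of $T$ instruments that are $\delta$-genuine is about $T\delta$-genuine. In this section we replace $T$ by a moderate factor. We first show why closeness of the entries alone cannot suffice.

\begin{example}
A hidden bit never changes, and each step shows a signal that agrees with it with probability $\frac12+\beta$. For $\beta=0$ the controller learns nothing. For any $\beta>0$ it learns the bit in about $\beta^{-2}$ steps. Splitting beliefs onto a grid of mesh $h\gg\beta$ raises their variance per step from about $\beta^2$ to about $\beta h$, and so overestimates the information. Small controllers underestimate it, since they need about $1/\beta$ memory states to learn the bit~\cite{HC}. \qed
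\end{example}

\noindent{\bf Stages.}
Fix $k\le n$. An \emph{extended matrix} $X$ has $n$ columns. It consists of an $n\times n$ \emph{physical part} $x$ with rows $x_1,\dots,x_n$, and of $n$ \emph{frames} $Y^1,\dots,Y^n$ with $k$ rows each. Let $Y^j/x_j$ be obtained by dividing each column of $Y^j$ by the corresponding entry of $x_j$. The frames are \emph{good} if every $Y^j/x_j$ has entries in $[\frac12,4]$ and a $k\times k$ minor of absolute value at least $\frac12$. We write $\approx$ for entrywise equality up to a factor $1\pm\kappa$.

A \emph{stage} is a forest. Each node $H$ carries a label and a nonnegative extended matrix $X_H$, and has mass $\mu(H)=\mass{x_H}$. Each inner node carries an instrument $\nu_H=(M_o)$ indexed by its children, with $X_{Ho}=X_HM_o$. The edge to $o$ has probability $\pi_o=\mu(Ho)/\mu(H)$ and mass $\mu(Ho)$. The roots have total mass at most~1, and all nodes have total mass at most $T$. Let $\mu(c)$ be the total mass of the nodes with label $c$. We require the following.
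\begin{description}
\item[(S1)] There are moderately many labels $c$, each with a status and a nominal matrix $X_c$, and $X_H\approx\mu(H)X_c$ if $H$ has label $c$. There are moderately many \emph{types} $\tau$, each with a source label, a target label and a nominal matrix $M_\tau$. Every edge has a type $\tau_o$, and $M_o\approx\pi_oM_{\tau_o}$. The entries of $X_c$ are at least $1/T$ for every target label $c$.
\item[(S2)] Running outcomes $M_o$ have rank at most $k$. If $\mu(c)>1$, the frames of $X_c$ are good.
\item[(S3)] Every inner node satisfies $\nu_H-\nu_H^0\prec\delta(\nu_H+\sigma_H)$, where $\nu^0_H$ is genuine and has the same outcomes as $\nu_H$. Here $\sigma_H$ is a family of further \emph{side outcomes} with substochastic sum. Each of them is $\approx\pi_oM_{\tau_o}$ for some number $\pi_o$ and some type whose source is the label of $H$.
\end{description}
Fix a negligible $\eta>0$, and let $f(\tau)$ be $\eta$ plus the mass of the edges of type $\tau$. Put $a_H=\sum_o\pi_o/f(\tau_o)$, summed over the outcomes of $\nu_H$ and $\sigma_H$. Let $1/\chi(c)$ be $\eta$ plus the mass of the leaves with label $c$.
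\begin{description}
\item[(S4)] $\sum_H\mu(H)a_H\le L$, and the same sum over the proper descendants of any node $H'$ is at most $L\mu(H')$.
\item[(S5)] $\chi(c)\le L\,(1+1/(\eta+\mu(c)))$ for every label $c$.
\end{description}

\begin{proposition}\label{prop:sim}
Let the physical parts of the roots of a stage be, up to a common factor, outcomes of a $\delta'$-genuine instrument, where $\delta'\le1$. If $L\delta\le1$, then replacing these outcomes by the leaves gives, up to a negligible error, a $(\delta'+L\delta)$-genuine instrument.
\end{proposition}

The idea of the proof is that a controller can pause at a frequently visited label, run experiments, and resume, almost without disturbing the system. The experiments let it imitate negative coefficients. We first find the quantities that experiments conserve, then build the experiments, and then the simulator.

\head{Conserved quantities.}
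For a matrix $M$ that leads from label $c$ to label $c'$, with nominal physical rows $x_j$ and $x'_j$, let
\[
\|M\|=\max_{j,q}\ (x_j|M|)(q)/x'_j(q)\qquad(\text{with }0/0=0).
\]
All errors in this section are measured in this submultiplicative norm. The product along a path of probability $\pi$ maps $X_c$ to $(1\pm O(\kappa))\pi X_{c'}$, however long the path is. So its norm is at most $(1+O(\kappa))\pi$.

A label or type is \emph{frequent} if its mass is at least $1/\kappa$. For a label $c$ and a type $\tau$ from $c$ to $c'$ we define three \emph{programs}. Each picks a start node in proportion to its mass and then follows the forest.
\begin{itemize}
\item $\Exc_c$ starts at a node with label $c$ and stops at the next such node.
\item $\Ret_\tau$ starts at the lower end of an edge of type $\tau$ and stops at the first node with label $c$ (at once if $c'=c$).
\item $\Fwd_\tau$ starts at a node that is the first with label $c$ on its branch, or at which a run of $\Ret_\tau$ stops. It stops after the next edge of type $\tau$.
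\end{itemize}
A run \emph{fails} if it meets a leaf before it is complete. The name of a program also denotes the total matrix of its successful runs. We write $f$ for $\mu(c)$ in the first case and for $f(\tau)$ in the others. The runs of one program are edge-disjoint pieces of the forest, with total initial mass at least $f-\eta$.

\begin{lemma}\label{lem:cons}
For every frequent label $c$ there is a projection $\Pi_c=\Exc_c+O(\kappa)$ with the following properties. For a type $\tau$ from $c$ to $c'$, put $S_\tau=\Ret_\tau\Pi_c$. Then
\begin{equation}\label{eq:one}
MS_\tau=\mathrm{diag}(M\mathbf 1)\,\Pi_c+O(\pi/f(\tau))\qquad\text{whenever }0\le M\le4\pi M_\tau .
\end{equation}
If $\tau$ is frequent, then $\Pi_{c'}S_\tau=S_\tau+O(1/f)$. Finally, for frequent $c$ and $\tau$, the relations
\begin{equation}\label{eq:prog}
\Exc_c\Pi_c=\Pi_c,\qquad\Ret_\tau\Pi_c=S_\tau,\qquad\Fwd_\tau S_\tau=\Pi_c
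\end{equation}
hold up to $O(1/f)$. They still do if the programs use other instruments, as long as no entry of a path product more than doubles.
\end{lemma}

\begin{proof}
Write $A=\Exc_c$ and $\mu=\mu(c)$, and let $x_j,Y^j$ be the parts of $X_c$. Let $M$ be the product along a nonempty path of probability $\pi$ that ends at label $c$. It has rank at most $k$, and its row space contains the frames of the last node. Each of these frames has rank $k$, so it spans the row space. Since the frames are good, for every row vector $u$ that is dominated by the $j$-th nominal row of the source,
\begin{equation}\label{eq:frame}
uM/\pi=vY^j+O(\kappa)\,x_j\qquad\text{with coefficients }v=O(1).
\end{equation}
As $X_cA=(1\pm O(\kappa))X_c$, we get $MA=M+O(\kappa\pi)$ and $A^2=A+O(\kappa)$. So the spectral projection $\Pi_c$ of $A$ for the eigenvalues near~1 is $A+O(\kappa)$, and $M(I-\Pi_c)=O(\kappa\pi)$.

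Let $\iota\le1$ be the mass of the first visits to $c$, and put $\Gamma=(\iota/\mu)(I-A)^{-1}$. Fix any row of the extended matrices. Average the excursions from state $q$ with the $q$-th entry of this row of $X_H$ as weight, in place of $\mu(H)$, and call the result $A'$. Then $(I-A')^{-1}$ maps the sum of this row over the first visits exactly to its sum over all visits. The entries and row deficits of $A'$ are within $1\pm O(\kappa)$ of those of $A$.

By the matrix-tree formula~\cite[Ch.~6]{FW}, each entry of $(I-A)^{-1}$ is a ratio of two polynomials in the off-diagonal entries and row deficits, of degree at most $n$ and with nonnegative coefficients. Hence $X_c\Gamma=(1\pm O(\kappa))X_c$. Now \eqref{eq:frame} gives $\Gamma=(\iota/\mu)I+A\Gamma=\Pi_c+O(\kappa)$. Since $\Gamma$ commutes with $\Pi_c$, we have $\Pi_c=\Gamma J$ with $\|J\|\le2$.

Fix $j$, and let a hidden state evolve along the forest, with the $j$-th rows of the roots as initial weights. For a function $g$ on states, list its values at the successive visits to $c$, followed by~0. We bound the weighted total variation of this sequence.

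Column $u$ of $\Gamma$ is a function $g\ge0$ with $Ag\le g$. The function $\min(g,g(q))$ has the same two properties for each state $q$. In the chain $A$ started from $\iota x_j$, its total expected decrease is at most $\iota x_jg\le2x_j(u)$. This decrease includes all downward jumps of $g$ from $q$. Upward jumps are on average no larger than downward ones. The chain uses each transition as often as the forest does, up to $1\pm O(\kappa)$. So the total variation is $O(x_j(u))$. By $\Pi_c=\Gamma J$, the same holds for column $u$ of $\Pi_c$.

The number $S_\tau(q',u)$ is the mean of the next value in the sequence, after an edge of type $\tau$ has led to state $q'$. If $f(\tau)\ge2\eta$, convexity therefore gives
\[
f(\tau)\sum_{q,q'}x_j(q)M_\tau(q,q')\,\bigl|S_\tau(q',u)-\Pi_c(q,u)\bigr|=O(x_j(u)).
\]
This proves \eqref{eq:one}, which is trivial for $f(\tau)<2\eta$. It also shows that the variation remains $O(x_j(u))$ if we insert the value $S_\tau(q',u)$ after every edge of type $\tau$. Telescoping along the runs of a program gives \eqref{eq:prog}. Only absolute differences are used, so the weights of the paths may double.

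Finally, let $C_\tau$ be the matrix of the program that runs from the lower end of one edge of type $\tau$ to that of the next. Telescoping gives $C_\tau S_\tau=S_\tau$ and $C_\tau\Pi_{c'}=\Pi_{c'}$ up to $O(1/f)$. So $Z=(I-\Pi_{c'})S_\tau$ satisfies $Z=C_\tau(I-\Pi_{c'})Z+O(1/f)$. Since $C_\tau(I-\Pi_{c'})=O(\kappa)$, we get $Z=O(1/f)$. \qed
\end{proof}

\noindent{\bf Genuine substitutes for the programs.}
The programs are not genuine. We work with substitutes of unknown quality, and later use the simulator to improve them.

To \emph{abort} at label $c$ means to stop and announce a leaf with label $c$, chosen in proportion to its mass (or a dummy outcome if there is none). An aborting outcome with matrix $M$ has \emph{cost} $\chi(c)\|M\|$. By (S5), $\chi(c)\le L(1+1/f(\tau))$ for every type $\tau$ incident with $c$.

A \emph{$D$-kit}, for $D\ge1$, provides a genuine instrument for every program of a frequent label or type. This instrument has one ordinary outcome, and aborting outcomes of total cost at most $D/f$. Its ordinary matrix is within $\kappa+D/f$ of that of the program, and satisfies its relation in \eqref{eq:prog} up to $D/f$. Aborting at once gives a kit for some finite $D$.

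Fix a $D$-kit, and put $e_\tau=LD/f(\tau)$ and $e_H=LDa_H$. A type or node is \emph{cheap} if this number is at most $\kappa$. Let $c$ be the label of a cheap node or an end of a cheap type, and let $A$ be the kit's matrix for $\Exc_c$. Then $A=\Pi_c+\Delta+O(D/f)$, where $\Delta=A(I-\Pi_c)=O(\kappa)$ and $\Delta\Pi_c=0$. Hence
\[
A^N=P_c+O(ND/f),\qquad\text{where }P_c=\Pi_c(I-\Delta)^{-1}.
\]
The matrix $P_c$ is a projection, with $P_c\Pi_c=\Pi_c$ and $\Pi_cP_c=P_c$. For $\tau$ from $c$ to $c'$, let $B_\tau=S_\tau P_c$. If $\tau$ is cheap, let $F_\tau$ be the kit's matrix for $\Fwd_\tau$, multiplied by $P_c$ on the left and by $P_{c'}$ on the right. For cheap $\tau$, the kit realizes $P_c$, $P_{c'}$, $B_\tau$ and $F_\tau$ with error and abort cost at most $e_\tau$.

For cheap types, all these matrices carry nominal frames to nominal frames up to $O(\kappa)$, and so do edges after division by their probability. Consider a product of $O(N)$ such factors that leads from $c$ back to $c$. By \eqref{eq:frame},
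\begin{equation}\label{eq:near}
P_c\cdot(\text{product})\cdot P_c=P_c+O(N\kappa).
\end{equation}
In particular $P_c$ has rank exactly $k$. Inverses below are taken in the algebra of matrices $P_cXP_c$, whose unit is $P_c$. By Lemma~\ref{lem:cons}, for cheap nodes and types we have, up to $O(e_H)$ and $O(e_\tau)$ respectively,
\begin{equation}\label{eq:trans}
\sum_oM_oB_{\tau_o}=P_c,\qquad P_{c'}B_\tau=B_\tau,\qquad F_\tau B_\tau=P_c,\qquad B_\tau F_\tau=P_{c'} .
\end{equation}
The first relation holds for every instrument dominated by $3(\nu_H+\sigma_H)$. The instrument may also have an outcome that is a multiple of $I$, for which we read $B_{\tau_o}$ as $P_c$. The last relation holds because $B_\tau F_\tau$ is idempotent up to $O(e_\tau)$, and is close to $P_{c'}$ by \eqref{eq:near}.

\head{Experiments.}
Write $P=P_c$. A complex matrix $X=PXP$ is \emph{estimable at price $p$} if there is a genuine instrument with the following properties. Its ordinary outcomes are complex numbers $\phi$ with $|\phi|\le L$. Its abort cost is at most $p$. The sums $\sum_\phi\nu_\phi$ and $\sum_\phi\phi\,\nu_\phi$ are within $p$ of $P$ and $X$ respectively. All prices are at least $1/T$, so they absorb negligible errors. We only use prices with $Lp\le\kappa$.

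\begin{lemma}\label{lem:coin}
\begin{enumerate}
\item[(a)] Sums, products and real parts of matrices estimable at price $p$ are estimable at price $Lp$. So is $X^{-1}$ if $\|X-P\|\le\frac12$. The matrix $P_{c'}B_\tau XF_\tau$ is estimable at price $O(p+Le_\tau)$ with the same bound on $\phi$, and likewise along a chain of $O(N)$ cheap types.
\item[(b)] Let $X$ be real and estimable at price $p$, with $\|X-P\|\le\frac1{100}$. Then some genuine instrument, a \emph{coin} for $X$, accepts with matrix $X/2$ and rejects with matrix $P-X/2$, with error and abort cost at most $Lp$.
\item[(c)] Let $\pi$ be a distribution, and let $v(o)$ be matrix polynomials in $z$ of degree $O(N)$. Suppose that for all $|g|\le1$ and $|z|\le\kappa$, the sum $\sum_o\pi_og(o)v(o)$ is estimable at price $p$, by an instrument whose outcomes $\phi\ne0$ have total norm $O(\pi(g\ne0))$. Then there are prices $p_o\le1$ with $\sum_o\pi_op_o\le Lp$ such that, if $p_o<1$, then $v(o)$ is estimable at price $p_o$ for all $|z|\le\kappa$.
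\end{enumerate}
\end{lemma}

\begin{proof}
(a) For a sum, run one of the two instruments at random and double $\phi$. For a product, run both and multiply the outcomes. By Cayley--Hamilton, $X^{-1}$ is a polynomial in $X$ of degree below $n$ with coefficients $O(1)$. For the last claim, apply $B_\tau$ before the instrument and $F_\tau$ after it, and use \eqref{eq:trans}.

(b) Subtract 1 from the real part of $\phi$, so that it estimates $X-P$. Repeat the instrument $h$ times, and let $\bar\phi$ be the average. For real $\lambda$ with $|\lambda|L\le1$,
\[
\textstyle\sum_\phi e^{\lambda\phi}\nu_\phi=P+\lambda(X-P)+O(\lambda^2L^2+p).
\]
In the equivalent vector norm $\|uP\|+\|u(I-P)\|$, the projection $P$ has norm~1. So the $h$-th power of this matrix has norm $O(1)\exp(h|\lambda|/2+O(h\lambda^2L^2+hp))$. By Chernoff's argument, for some moderate $h$ the event $|\bar\phi|>1$ has negligible norm. Accept with probability $(1+\bar\phi)/2$, clipped to $[0,1]$.

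(c) Let $U$ be a set of outcomes, and let $d$ be the dimension of the span of $v(U)$. Give this span the norm with unit ball $\{\sum_{o\in U}\pi_og(o)v(o):|g|\le1\}$. The dual norm of a functional $\ell$ is $\sum_{o\in U}\pi_o|\ell(v(o))|$. An Auerbach basis therefore shows that $\sum_{o\in U}\pi_o\|v(o)\|\le d$. So the outcomes of norm at most $2d/\pi(U)$ carry at least half of $\pi(U)$.

For such an outcome, $v(o)$ is $2d/\pi(U)$ times a sum as in the hypothesis, with $g$ supported on $U$. Repeat the instrument for this sum $\lceil1/\pi(U)\rceil$ times and add the outcomes. The event that more than $N$ of them are nonzero has negligible norm, so we may truncate there. After rescaling, this estimates $v(o)$ at price $Lp/\pi(U)$.

Start with all outcomes, remove those just treated, and repeat. Each round contributes at most $Lp$ to $\sum_o\pi_op_o$. After at most $\log T$ rounds we have $\pi(U)\le Lp$, and the remaining outcomes get price~1. \qed
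\end{proof}

\noindent{\bf The simulator.}
Write $\nu_H-\nu_H^0=t(\nu^1-\nu^2)$ as in (S3), so that $t\le2\delta$. Let $\omega$ play $\nu^2$ with probability $\kappa t/\delta$ and do nothing otherwise. Doing nothing counts as a side outcome. Then $\omega$ is genuine, and $\omega_o\le\kappa M_o$ for all children $o$. Moreover
\[
\nu^s_H=(1-s)\nu_H+s\,\omega\quad\text{is genuine for }s_0\le s\le1,\text{ where }s_0=\delta/\kappa .
\]
We write $M^s_o$ for its matrix at the child $o$.

The simulator walks down the forest and is either \emph{live} or \emph{paused}. At a node $H$ with label $c$, and with $P=P_c$, it acts as follows.
\begin{itemize}
\item If live, it plays $\nu^s_H$. If the outcome is a child, it moves there and stays live. After a side outcome it applies the corresponding $B_\tau$, and then \emph{synthesizes} the factors $G_o=M_o-\omega_o$.
\item If paused, it becomes live at $H$ with probability $\frac12$. Otherwise it synthesizes the factors $G_o=(2I-P)M_o$.
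\end{itemize}
We describe the run by unnormalized row vectors over the hidden states. A paused simulator holds a vector $uP$ that stands for a \emph{virtual} vector $u$. To synthesize means to end up paused at each child $o$ with virtual vector $uG_o$. If synthesis were exact, the sum of the live and virtual vectors would follow the stage exactly, because
\begin{equation}\label{eq:ideal}
M^s_o+s(M_o-\omega_o)=M_o,\qquad\tfrac12PM_o+\tfrac12(2I-P)M_o=M_o .
\end{equation}

\subhead{Windows.}
To recover $u$ from $uP$ we need a $k$-dimensional space that contains $u$. It is given by a product $Q$ over the last few edges, the \emph{window}. There are three cases.
\begin{itemize}
\item If the simulator is live, $Q$ is the product of the matrices it has played since it last became live, but of at most the last $N$.
\item If it was paused on the preceding edge by a side outcome, $Q$ is the window of that synthesis times its factor $G_o$.
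\item Otherwise $Q$ is the matrix $M_o$ of the preceding edge.
\end{itemize}
The first $N$ edges of a simulation have no window and are treated separately. Let $\tau_1,\dots,\tau_m$ be the types of the window, and put $B=PB_{\tau_m}\cdots B_{\tau_1}$. Formally, the virtual vector of a paused vector $u'$ is $u'(BQP)^{-1}BQ$.

Live vectors also lie in the row space of $BQ$, up to a small error. If the window is shorter than $N$, it began just after a projection was applied, and the error is that of the projection. If it has length $N$, each factor divided by its probability is within $O(\kappa)$ of rank $k$. So the $(k+1)$-th exterior power of the normalized product has norm at most $2^{-N}$, and the Schur complement of its invertible $k\times k$ block is negligible.

\subhead{Synthesis.}
Put $R=\sum_oG_oB_{\tau_o}$ in the live case and $R=P$ in the paused case. In the live case, \eqref{eq:trans} shows that the side outcomes, followed by their matrices $B_\tau$, have total matrix $s(R+O(e_H))$. Define
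\[
K_o=(BQR)^{-1}\,BQ\,G_oB_{\tau_o}.
\]
Then $K_o=\pi_o(P+O(N\kappa))$ for cheap types by \eqref{eq:near}, and $\sum_oK_o=P+O(e_H)$. For $u$ in the row space of $BQ$, we have $uRK_o=uG_oB_{\tau_o}$.

The simulator draws $o$ with probability $\pi_o$ and tosses a coin for $K_o/\pi_o$. It repeats this until a coin accepts, and then applies $F_{\tau_o}$. Up to errors, a round rejects with matrix $P/2$, so the whole loop yields $K_oF_{\tau_o}$. By \eqref{eq:trans} the result is $uG_oP_{c'}$, where $c'$ is the label of the child. Its virtual vector is $uG_o$, because $uG_o$ lies in the row space of the new window.

We need the errors to be analytic in $s$. The matrix $K_o=K_o(s)$ is analytic for $|s|\le\kappa$ and real for real $s$. For each toss, draw $z$ on the circle $|z|=\kappa$ from the Poisson kernel at $s$, and use a fixed coin for $\mathrm{Re}\,K_o(z)/\pi_o$. The average is a coin for $K_o(s)/\pi_o$. The Poisson kernel is a bounded analytic function of $s$ for $|s|\le\kappa/2$. So the simulator extends, as a linear recursion on vectors, to these complex $s$.

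\subhead{Prices.}
Every matrix needed for $K_o(z)$ arises, by the operations of Lemma~\ref{lem:coin}(a), from products of the following kind. Start with the projection at a node $H_0$, take one factor on each of at most $N+2$ edges, and return by the matrices $B_\tau$. Each factor is $M^z_o$, $M_o$ or $\nu^0_o$, except that one may be $\omega_o$. The last outcome may be summed out. Only $O(N^2)$ patterns occur.

To estimate an average of such products, walk down from $H_0$. Where the pattern asks for $\nu^0$, play it. Elsewhere play $\nu^{s_0}_H$ with probability $1-1/N$ and $\omega$ with probability $1/N$. Weights of modulus at most $1+3/N$ on these two options give $M^z_o$, and the weight $N$ gives $\omega_o$. Let $\phi$ be the product of the weights and of the value of $g$ on the path. At a side outcome, a leaf, or a node that is not cheap, go back early with $\phi=0$. Abort after a type that is not cheap.

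By \eqref{eq:trans}, used from the last edge upwards, the total matrix of this walk is the projection at $H_0$. Its error and abort cost are at most $L$ times the expected sum of $e_H$ over the cheap nodes visited. So Lemma~\ref{lem:coin}(c) applies, with $v$ equal to the product divided by its probability on cheap windows, and zero on the others.

The \emph{price} $p_o$ of an edge is $L$ times the sum of the prices of all products it may need and of the numbers $e_H,e_\tau$ along its windows. If this is too large to be used, we set $p_o=1$. Let $\bar p=\sum_o\pi_op_o$ and $r_o=p_o+\bar p$. The simulator aborts if it draws an edge of price~1, if it meets a side outcome of a type that is not cheap, or if it has to synthesize when $\bar p$ is too large to be used.

In all cases, synthesis produces the child $o$ with error at most $L\pi_or_o$, and its abort cost is at most $L(\bar p+a_H)$. By (S4), the expected sum of the numbers $r$ is
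\begin{equation}\label{eq:sum}
\text{at most $LD$ below any node, and at most $LD/f$ along a program.}
\end{equation}

\begin{lemma}\label{lem:path}
Let $|s|\le\kappa/2$, and start the simulator live with a vector of norm~1. Consider a path with $L|s|\sum r\le1$, and divide all vectors by the probability of the path. Then the live vectors have total norm $O(1)$, and the paused ones have total norm $O(|s|)$. The sum of the live and virtual vectors differs from the true product by at most $L|s|\sum r$.
\end{lemma}

\begin{proof}
We use induction along the path. On each edge the paused norm is multiplied by at most $\frac34$ and increased by $O(|s|)$. By \eqref{eq:ideal}, the sum of the live and virtual vectors is multiplied by $M_o/\pi_o$, with an error of at most $L|s|r_o$. Errors are propagated by path products, whose normalized norm is at most~2. This gives the last claim. The live vectors whose windows are shorter than $N$ come from pauses, so their total norm is $O(N|s|)$. The one remaining live vector is then bounded by the last claim. \qed
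\end{proof}

\noindent{\bf Proof of Proposition~\ref{prop:sim}.}
\emph{Improving the kit.} Run the simulator with $s=s_0$ on each program. On the first $N$ edges play $\nu^0$ instead, which changes path products by a factor $(1\pm\delta)^N$. Abort when the program fails, or when $Ls_0\sum r$ exceeds~1. This is a genuine instrument.

A paused vector at label $c$ and its virtual vector have the same image under $\Pi_c$. So Lemmas~\ref{lem:cons} and~\ref{lem:path}, together with \eqref{eq:sum}, give the relations \eqref{eq:prog} up to $(L+Ls_0D)/f$. Failures of the program cost at most $L/f$, since the leaves of each label contribute $O(1/f)$. The other aborts cost at most $(L+Ls_0D)/f$, by \eqref{eq:sum}, (S4) and Markov's inequality. The ordinary matrix differs from that of the program by these errors and by $O(N\delta+s_0)\le\kappa$.

Thus a $D$-kit yields an $(L+Ls_0D)$-kit. We may assume $Ls_0\le\frac12$, and iteration gives a kit with moderate $D$. Fix such a kit.

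\emph{Extrapolation.} Let $\nu^*$ be the instrument in the statement, with leaves in place of roots. Let $\nu^*(s)$ be obtained by running the simulator from the roots instead. The first $N$ edges get price~1.

By \eqref{eq:sum}, the sum of the numbers $r$ has geometric tails, so it exceeds a suitable moderate bound only with negligible probability. From that point on we let $\nu^*(s)$ follow the instruments $\nu_H$. We also drop the aborts at labels whose leaves have mass below $\eta$. Both changes are negligible.

There is now an $s_1=1/L$ such that Lemma~\ref{lem:path} applies to all paths for $|s|\le s_1$. Each leaf is then reached with entrywise relative error at most $L|s|$. The total abort cost is at most $L|s|$, so aborts also add at most $L|s|\nu^*$. After decreasing $s_1$, the family $\nu^*(s)$ is analytic, and
\[
\nu^*(0)=\nu^*,\qquad|\nu^*(s)-\nu^*|\le\nu^*/2\qquad\text{for }|s|\le s_1 .
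\]
For real $s\in[s_0,s_1]$ it is $\delta'$-genuine up to a negligible error, by Lemma~\ref{lem:calc}(a).

On $[0,s_1/2]$ this family is within $2^{-N}\nu^*$ of a polynomial of degree $N$. A real polynomial $g$ of degree $N$ satisfies $\max|g'|\le(4N^2/s_1)\max|g|$ on this interval, by A.~A.~Markov's inequality. Hence $|g(0)|\le(1+Ls_0)\max_{[s_0,s_1/2]}|g|$. So evaluation at~0 is integration against a signed measure on $[s_0,s_1/2]$ of total mass~1 and variation at most $1+Ls_0$.

Up to a negligible error, therefore, $\nu^*=\nu^++\alpha(\nu^+-\nu^-)$ with $\alpha\le L\delta$, where $\nu^\pm\le2\nu^*$ are $\delta'$-genuine. This identity gives $\nu^+\le(1+\alpha)\nu^*$. So $\nu^*$ is $(\delta'+O(\alpha))$-genuine. \qed

\section{Upper Bounds for Discounted Objectives}\label{sec:alg}

\begin{theorem}\label{thm:disc}
Given a POMDP with $n$ states, rewards in $[0,1]$, and $\gamma,\eps\in(0,1)$, the value $\val_\gamma$ can be approximated within $\eps$ in deterministic time $(\log(4/\gamma)/\eps)^{\poly(n)}$ times a polynomial in the input size.
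\end{theorem}

The relaxation has $n$ levels. A \emph{phase} of level $k$ calls level $k+1$ repeatedly and multiplies the matrices it receives. It returns the product when the game ends or the product is almost of rank below $k$. A call to level $n+1$ is one action. Thus the running outcomes received by level $k$ have rank at most $k$.

The controller gets two kinds of extra information. Received matrices are split onto finite nets, and Gaussian noise is added to the product from time to time. Both have amplitude $\delta=\eps/N^{\poly(n)}$, which is fixed at the end. Their directions are learned while the algorithm runs, by the following data structure.

\head{Ladders.}
A \emph{ladder} for a $d$-dimensional space has a \emph{rung} for every power of two $m\in[2^{-N},T^2]$. Each rung has a basis $V_1,\dots,V_d$, initially a well-conditioned basis scaled by $2^{-N}$. An \emph{item} is a weighted Gaussian vector with mean $v$ and covariance $\Sigma$, possibly $\Sigma=0$. It \emph{fits} a rung if $\|v\|_2^2+\mathrm{tr}\,\Sigma\le36d^4$ in the coordinates of that rung. Its own rung is the largest one that it fits, and it \emph{misses} all larger ones. An item that fits no rung misses them all.

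Rung $m$ is \emph{updated} when the items that have missed it since its last update reach total weight $m$. For each of them write $u_0=v$ and $\Sigma=\sum_{l=1}^du_lu_l^{\top}$. Some $u_l$ has a coordinate of absolute value at least $3d$. So there is an index $i$, and a choice of $\pm u_l$ or $0$ for each item, such that the weighted average has $i$-th coordinate at least~3. This average, rounded to $N^2$ bits, replaces $V_i$. Up to rounding,
\begin{equation}\label{eq:basis}
V_i=\frac1m\sum_{\text{items}}\text{weight}\cdot\mathbb E[g(y)\,y]\qquad\text{with }|g|\le2,
\end{equation}
where $y$ is a sample of the item. Here $g$ is a constant, or a multiple of the sign of one Gaussian coordinate.

An update at least doubles the determinant of the basis, and all our items are bounded. So a rung is updated fewer than $N^2$ times. The items with rung $m$ therefore have total weight at most $2N^2m$. Define the \emph{leverage} of an item as its weight divided by its rung, or by $2^{-N}$ if it has none. The total leverage of a ladder is $O(N^3)$.

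\head{Records and configurations.}
A \emph{label} is a status together with a point of a multiplicative grid of ratio $1+\kappa/20$ on extended matrices. A \emph{type} consists of two labels and a point of such a grid on $n\times n$ matrices. Entries range over $[1/T,T]$, so both sets have moderate size.

A \emph{record} of level $k$ contains the following data:
\begin{itemize}
\item a \emph{stage index} $(t,E)$ and a label;
\item a \emph{parameter} $(X,\Sigma)$, where $X$ is an extended matrix with $\mass x=1$, and a \emph{box} (defined below) that contains the parameter;
\item during a step, a \emph{layer} $\lambda$, a try number $i$, and a pending matrix $Z$.
\end{itemize}
The parameter describes a Gaussian extended matrix. Its physical part has mean $x$ and covariance $\Sigma$. Its frames are $(I+\delta\Xi_j)Y^j$, with independent standard Gaussian $k\times k$ matrices $\Xi_j$. The initial record has $(t,E)=(0,4T)$, $x=I$ and no noise. Its frames repeat the physical rows, and it has a label and a box of its own.

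A \emph{configuration} is a stack of records of levels $1,\dots,k$. Its \emph{cell} is everything except the parameters. The \emph{context} of a record is the cell of the stack of records of smaller level. Configurations carry weights. Products are always normalized to mass~1, and the scalar goes into the weight.

\head{Moves.}
If the top record is between steps, the controller has two options. It may \emph{delay}, which halves $E$. Or it may begin a step in a layer $\lambda\in\{-N,\dots,N\}$, with $Z=I$ and $i=1$. During a step, the record calls the next level. For $k<n$ this pushes an initial record. For $k=n$ the controller chooses an action, whose outcomes are returned.

A matrix $M$ returned to level $k$ is processed as follows.
\begin{enumerate}
\item Normalize $U=ZM$. Its type $\tau$ consists of the current label and the grid points nearest to $U$ and to the normalized $XU$. The matrix $U$ is an item for a ladder indexed by the context, the stage index, $\tau$, $\lambda$ and $i$. If the game is over, return $xU$.
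\item Every basis of such a ladder has a finite \emph{net} of matrices of rank at most $k$. In the coordinates of the basis, the net comes within $\ell_1$-distance $\delta/2$ of every fitting matrix of rank at most $k$. Let $W$ be the net point for $U$ on its rung. Split $U$ into $W$, with probability $\frac12$, and the matrices $W\pm\delta V_l$, so that the mean is $U$. A matrix $W\pm\delta V_l$ becomes the new $Z$, and the next try begins. The outcome $W$ completes the step, and the Gaussian is multiplied by $W$ on the right.
\item If now all $k\times k$ minors of $x$ have absolute value at most $2^{-N}$, the phase ends. It returns a matrix of rank below $k$ at negligible distance from $x$, found by Gaussian elimination with complete pivoting.
\item Otherwise look up the rung of $(x,\Sigma)$ in a second kind of ladder. It is indexed by the context, the stage index, the new label and $W$. Its space consists of the matrices whose rows lie in the row space of $W$. The stage continues if $\Sigma\succeq\delta^2I$ in the coordinates of the rung, and every $Y^j/x_j$ has a $k\times k$ minor of absolute value at least~1.
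\item If not, $(x,\Sigma)$ becomes an item for this ladder. We increase $t$ by one, add $\delta^2I$ to $\Sigma$ in the coordinates of the rung, and reset the frames and the label.
\end{enumerate}
To reset $Y^j$, divide the row space of $x$ entrywise by $x_j$. By taking a maximal minor, choose a basis of this space that has entries in $[-1,1]$ and contains an identity submatrix. Add~2 to all entries, and multiply by $x_j$ again. Then $Y^j/x_j$ has entries in $[1,3]$ and a minor equal to $2k+1$.

The process \emph{quits} if $\lambda=N$, if $i>N$, if $E<2^{-N}$, or if an item has no rung.

A record that does not have the initial parameter is \emph{legal} if it meets the following conditions:
\begin{itemize}
\item $t\le N^2$, the entries of $x$ are at least $2/T$, and $X$ is within $1\pm\kappa/10$ of its label;
\item each $Y^j/x_j$ has entries in $[1,3]$ and a $k\times k$ minor of absolute value at least~1;
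\item each physical entry has standard deviation at most $\kappa/N^2$ times its mean.
\end{itemize}
Only moves with legal successors are allowed.

\subhead{Boxes.}
A box is a set of parameters whose Gaussians are close to a central one. In coordinates where the central Gaussian is standard, their means and covariances differ from it by at most $N^{-4}$ per entry. We rescale these coordinates to $[-1,1]$.

Each basis of a ladder of the second kind needs only $(N/\delta)^{\poly(n)}$ boxes. Indeed, after rule~4 or~5 the physical mean and covariance are bounded in its coordinates, and $\Sigma\succeq\delta^2I$. The frames are well-conditioned bases of the row space of $W$. A move assigns the first box that contains the new parameter.

\head{The linear program.}
A \emph{flow} is a measure on pairs of a legal configuration and a choice. Its \emph{inflow} consists of the initial configuration, with weight~1, and of all successors. Its \emph{loss} is the weighted sum of row $q_0$ over the lost outcomes returned by level~1.

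Consider a cell whose top record is between steps. Let $w_\lambda$ be the weight that chooses layer $\lambda$ there. Let $\ell_\lambda$ be the total leverage, in rule~1, of the records with the same context, stage index, label and box, and with layer $\lambda$. Let $\Lambda$ be a moderate bound on the total leverage of all ladders of the first kind in one context. We minimize the loss subject to four constraints.
\begin{description}
\item[(L1)] The total weight is at most $T$.
\item[(L2)] In every cell, the flow and the inflow have the same moments of degree at most $N$ in the box coordinates.
\item[(L3)] In every cell between steps, $2^\lambda\sum_{\lambda'>\lambda}w_{\lambda'}\le\ell_\lambda\le2^\lambda\sum_{\lambda'}w_{\lambda'}$ for all $\lambda$.
\item[(L4)] In every such cell, the weight that delays is $\frac{E}{8\Lambda}\sum_\lambda\ell_\lambda$.
\end{description}

\head{The algorithm.}
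Solve the linear program for the current ladders, with error at most $2^{-N}$. Add a multiple of the solution to an \emph{accumulated flow}, and feed its items to the ladders. Take the largest multiple for which no rung passes its threshold and the multiples sum to at most~1. Update the rungs that have reached their thresholds, and repeat. When the multiples sum to~1, output one minus the accumulated loss.

Old nets and boxes are kept, and each part of the accumulated flow keeps the moves of its own iteration. The accumulated flow satisfies (L1)--(L4) up to negligible errors.

\begin{lemma}\label{lem:complete}
In every iteration, the linear program has a solution whose loss is at most $1-\val_\gamma$, up to a negligible error.
\end{lemma}

\begin{proof}
We define a policy and take its occupation measure, so that flow and inflow coincide. A configuration represents a belief, namely row $q_0$ of the product of all its matrices $x$ and $Z$. We choose actions that are optimal for this belief. The optimal losing probability is concave and homogeneous in the belief, so its total does not increase under splitting or quitting. This bounds the loss.

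We choose layers by induction from level $n$ down to level~1. Let $h_\lambda$ be the leverage per unit weight that results from layer $\lambda$, with $h_N=0$. Give the layers $-N,-N+1,\dots$ the probabilities $2^\lambda/h_\lambda$ until the total would reach~1, and give the last one the remainder. This satisfies (L3). Then choose the odds of delaying so that (L4) holds.

It remains to check (L1) and legality. Consider the ratios between entries in a common row or column. They are at most $1/p_0$ for actions, and products do not increase them. The splits of one level multiply them by at most~2. This gives the lower bound on the entries. It also bounds weights by $(2^n/p_0)^{2n+1}$ times true probabilities. There are at most $1/p_0$ actions in expectation, and at most $2N$ delays in a phase, so (L1) holds.

Right multiplication replaces the columns of $Y^j/x_j$ by convex combinations. So the entries stay in $[1,3]$. For the same reason, the largest $k\times k$ minor of $x/x_j$ never increases. Between resets it is proportional to that of $Y^j/x_j$. A reset caused by the frames thus follows a drop by a factor of~3 for some $j$. By rule~3, this happens $O(N)$ times in a phase.

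Every other reset at least doubles $\det\Sigma$. Express perturbations of $x$ in terms of $k$ fixed rows of $x$ that contain a maximal minor. In these coordinates, $\Sigma$ changes only at resets. After the first reset its determinant stays between $2^{-O(N)}$ and $2^{O(N)}$, by rule~3. So $t\le N^2$. Finally, each reset adds $O(\delta)$ to the relative standard deviations, and nonnegative matrices do not increase them. \qed
\end{proof}

\begin{lemma}\label{lem:time}
The algorithm runs in time $(N/\delta)^{\poly(n)}$ times a polynomial in the input size.
\end{lemma}

\begin{proof}
A context has moderately many ladders of the first kind. Over the whole run they create $(N/\delta)^{\poly(n)}$ net points. The same bound follows for the ladders of the second kind and the boxes of the context. There are $n$ levels, so it also holds for the total number of cells and rungs. Every iteration but the last updates a rung.

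The linear program has $(N/\delta)^{\poly(n)}$ constraints and a continuum of columns. For a fixed cell and choice, a column is a piecewise rational function of $\poly(n)$ real variables. Its degree and the number of polynomials that define its pieces are $(N/\delta)^{\poly(n)}$.

Sign conditions of $s$ polynomials of degree $d$ in $v$ variables can be enumerated and sampled in time $(sd)^{\poly(v)}$ times a polynomial in the bit size~\cite{BPR}. So we can optimize any linear function over the columns to the required precision. The ellipsoid method on the dual, with bounded multipliers and a binary search on the loss, then yields a finitely supported solution~\cite{GLS}. Nets are found by the same sampling. In each small cube, search for a product of an $n\times k$ and a $k\times n$ matrix, and round the two factors. \qed
\end{proof}

\begin{lemma}\label{lem:sound}
If $L^{n+1}\delta\le1$, then some strategy loses with probability at most the accumulated loss plus $L^{n+1}\delta$.
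\end{lemma}

\begin{proof}
\emph{Smoothing.} Attach to every configuration of the accumulated flow independent samples $y_1,\dots,y_k$ of its Gaussians. Let moves act on the samples as on the parameters: multiply by $W$, and draw fresh noise and frames in rule~5. Then the successors carry samples with the right laws.

Consider a box and a sample within distance $N$ of its centre, in standard coordinates. All other samples have negligible weight. The density at this sample, divided by the central density, is an analytic function of the mean and covariance. It is within $1\pm1/N$ on the complex box that is $\sqrt N$ times larger. So its Taylor polynomial of degree $N$ has negligible error, and the absolute values of its coefficients sum to $O(1)$. This has two consequences.
\begin{itemize}
\item By (L2), the flow and the inflow induce the same measure on pairs (cell, samples), up to a negligible error.
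\item Conditioning on samples changes the relative weights within their boxes by a factor of at most~2.
\end{itemize}

\emph{The induction.} We show, for $k=n,\dots,1$, that a call to level $k$ returns a $\delta_k$-genuine instrument, where $\delta_{n+1}=\delta$ and $\delta_k=L\delta_{k+1}$. More precisely, condition on the context and on the samples of the smaller levels. Then the returned flow, divided by the weight of the calls, is such an instrument up to a negligible error. This is claimed for all calls outside a set of negligible weight.

Fix such a condition, and define a process of level $k$ as follows. Before each move, keep the cell and the sample $y_k$, and redraw the parameters and the choice from the smoothed flow conditioned on them. Calls to level $k+1$ are instruments by induction. The weighted physical part of $y_k$ is thus multiplied by the outcomes of instruments, and it receives noise of mean zero in rule~5.

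The smoothed flow satisfies the balance equation of this process up to a negligible error. Every step ends the game with probability at least $p_0/2$. So the smoothed flow is the occupation measure of the process, up to a negligible error. By Markov's inequality, all errors are also negligible relative to the node at hand, outside a set of negligible weight. We turn the exceptional nodes into leaves and ignore them afterwards.

Quitting is negligible too. For $\lambda=N$ this follows from (L3), for small $E$ from (L4), and for items without a rung from the bound on leverage. The case $i>N$ has probability about $2^{-N}$ per step.

\emph{Each stage index gives a stage.} Fix $(t,E)$. The inner nodes are the histories at which a step begins, and their instruments are the complete steps. The decision to delay is part of the preceding outcome and creates a leaf. The matrices $X_H$ are the weighted samples $y_k$ divided by $E$. By (L4) and the choice of $\Lambda$, the roots have mass at most~1. We ignore stages with negligible $E$. Conditions (S1) and (S2) follow from legality and from the choice of the nets.

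For (S3), fix a label and a layer $\lambda$. Let $\rho_\lambda$ be the weighted family of the outcomes of all steps taken at this label in this layer. It is a multiple of an instrument. The multiple is at most $L2^{-\lambda}$, by (L1) and the left inequality of (L3). Let $\rho^i_\lambda$ be the same family, stopped before the $i$-th split. By \eqref{eq:basis}, each basis vector of a rung $m$ used in that split is either negligible, or $1/m$ times a combination of outcomes of $\rho^i_\lambda$. This combination has bounded coefficients, and involves outcomes of the same type with total weight $O(m)$.

A split replaces an outcome $wU$ by outcomes $wb_lU_l$ with probabilities $b_l$. This is the mere randomization $(wb_lU)_l$ plus the family $(wb_l(U_l-U))_l$. The latter sums to zero, and $U_l-U$ has coordinates of $\ell_1$-norm at most $2\delta$. For a step with leverage $\ell$, these families therefore have the form $\psi\rho^i_\lambda$ of Lemma~\ref{lem:calc}(b). Here $\alpha=O(\delta\ell)$, and $|\psi|\rho^i_\lambda$ is at most $O(\delta)$ times the split outcomes.

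Apply this first to $\rho_\lambda$ itself, whose total leverage is moderate. By Lemma~\ref{lem:calc} and induction on $i$, each $\rho^i_\lambda$ is a multiple of an $L\delta_{k+1}$-genuine instrument.

Now let $H$ be a node, with leverage $\ell_{H,\lambda}$ per unit weight in layer $\lambda$. Call a try \emph{unsplit} if it makes the same random choices but keeps the matrix $U$. Unsplit steps are within a factor~2 of the real ones. By telescoping, $\nu_H$ is the unsplit step, plus the sum over $\lambda$ and $i$ of $\psi\rho^i_\lambda$ followed by the remaining unsplit tries. Lemma~\ref{lem:calc} gives
\[
\textstyle\nu_H-\nu^0_H\ \prec\ L\delta_{k+1}\bigl(\nu_H+\sum_\lambda\ell_{H,\lambda}\,\rho_\lambda\bigr).
\]
The right inequality of (L3) gives $\ell_{H,\lambda}=O(2^\lambda)$. So $\sigma_H=L^{-1}\sum_\lambda\ell_{H,\lambda}\rho_\lambda$ has substochastic sum, and (S3) holds with $L\delta_{k+1}$ in place of $\delta$.

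An item of mass~1 can fit only a rung that has been updated. So if its rung is $m$, its ladder has received weight at least $m$. Up to a negligible error, at least half of this weight completes a step of the same type. Choosing $\eta$ above these errors, we get $a_H\le LE\sum_\lambda\ell_{H,\lambda}$. By (L4), at every decision the probability of stepping, multiplied by $a_H$, is at most $L$ times the probability of delaying. A branch delays at most once in a stage, so (S4) holds.

For the same reason, a label at which steps have more than negligible weight has total leverage at least $\frac12$. By (L4), its leaves then have mass at least $1/L$. At any other label, all but a negligible mass of the nodes are leaves. This gives (S5).

\emph{The Gaussian noise.} Rule~5 replaces a leaf $wy$ by the family $w(y+\delta\sum_l\xi_lV_l)$, indexed by a standard Gaussian vector $\xi$. We may assume $\|\xi\|_2\le N$. By \eqref{eq:basis}, the added term is a signed combination of leaves of the same stage with the same label, and it sums to zero over $\xi$. A rung $m$ is used by weight $O(N^2m)$. So Lemma~\ref{lem:calc}(b) applies with $\alpha\le L\delta$, and the added term is $\prec L\delta$ times the instrument.

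There are moderately many stage indices. Treat them in order, applying Proposition~\ref{prop:sim} and the preceding paragraph to each. The instrument of final samples is then $L\delta_{k+1}$-genuine. Merging the outcomes that differ only in $y_k$ replaces each sample by its mean. Up to the negligible change in rule~3, this is the returned instrument. The induction is complete.

Level~1 returns only when the game is over. Its instrument is within a factor $1\pm\delta_1$ of a genuine one, up to a negligible error, and this gives the strategy. \qed
\end{proof}

\noindent{\bf Proof of Theorem~\ref{thm:disc}.}
Take $\delta=\eps/(4L^{n+1})$. By Lemma~\ref{lem:complete}, the output is at least $\val_\gamma$ up to a negligible error. By Lemma~\ref{lem:sound}, it is at most $\val_\gamma+\eps/4$. The mixing in Section~\ref{sec:def} costs another $\eps/4$. Lemma~\ref{lem:time} gives the running time. \qed

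\section{Optimal Bounds for Safety and for Interactive Proofs}

\noindent{\bf Safety objectives.}
We reduce safety to discounting with a doubly exponential horizon. The argument is a quantitative form of the one used for positive safety in~\cite{CDH}. Bounds of this order go back to~\cite{CL}.

\begin{lemma}\label{lem:horizon}
Make the unsafe states absorbing, give them reward~0, and give the safe states reward~1. Let $p$ be the least positive transition probability. Put $m=2^n$, $h=m\lceil n/(\eps^2p^m)\rceil$ and $\gamma=\eps/h$. Then the safety value $v$ satisfies $v\le\val_\gamma\le v+3\eps$.
\end{lemma}

\begin{proof}
Let $v_h$ be the optimal probability of being safe for $h$ steps. Clearly $v\le\val_\gamma\le v_h+\gamma h$. Take a pure strategy that attains $v_h$, and cut the $h$ steps into blocks of length $m$. In some block, the play becomes unsafe with probability at most $m/h$.

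For each observed history at the start of this block, let $b(q)$ be the joint probability of the history and the safe state $q$. Let $S$ be the set of states with $b(q)\ge\eps\|b\|_1/n$. If one strategy is surely safe from all states of $S$, we switch to it and lose at most $\eps\|b\|_1$.

Otherwise, by the subset construction, every pure strategy has a play from $S$ that becomes unsafe within $m$ steps. The block then loses at least $\eps p^m\|b\|_1/n$ on this history. So the histories of this second kind have total safe probability at most $\eps$. Hence $v\ge v_h-2\eps$. \qed
\end{proof}

\begin{theorem}\label{thm:safe}
Given a POMDP with a safety objective and $\eps>0$ in binary, the safety value can be approximated within $\eps$ in exponential time. The problem is EXPTIME-hard for every fixed $\eps<\frac12$.
\end{theorem}

\begin{proof}
In Lemma~\ref{lem:horizon}, $\log(1/\gamma)$ is at most exponential in the input size. So is the running time in Theorem~\ref{thm:disc}. For the lower bound, the reduction for positive safety in~\cite[Section~4]{CDH} turns an alternating polynomial-space machine and a word into a POMDP, in polynomial time. Its safety value is~1 if the word is accepted, and~0 otherwise. \qed
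\end{proof}

The upper bound also holds for reachability values when every strategy almost surely reaches either the target or a losing sink, since reaching the target is then the same as avoiding the sink.

\head{Interactive proofs.}
A language is in $\mathrm{IP}(\text{log-space})$ if it has a logarithmic-space verifier with private coins and no time bound, with the following two properties. On a member, some prover makes it accept with probability at least $\frac23$. On a nonmember, it halts and rejects with probability at least $\frac23$ against every prover~\cite{Con93}. Halting matters here: without it, every recursively enumerable language has such a verifier~\cite{CL}.

\begin{theorem}\label{thm:ip}
$\mathrm{IP}(\text{\rm log-space})=\mathrm{EXPTIME}$.
\end{theorem}

\begin{proof}
The inclusion of EXPTIME is known~\cite{Con91,DS,Con93}. For the converse, fix a verifier and an input, and build a POMDP as follows. Its states are the polynomially many configurations in which the verifier waits for a symbol from the prover. We add a start state, an unsafe sink for rejection, and a safe sink for runs that accept or compute forever without communicating. Actions are the symbols of the prover, and the observation is the last symbol sent by the verifier. The transition probabilities are absorption probabilities of a Markov chain of polynomial size, so they can be computed in polynomial time.

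Strategies correspond to provers. The safety value is therefore at least $\frac23$ on members and at most $\frac13$ on nonmembers. Theorem~\ref{thm:safe} distinguishes the two cases. \qed
\end{proof}

Table~\ref{tab} places the new bound next to the qualitative ones.

\begin{table}
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
 & Positive & Almost-sure & Approximate value\\
\hline
Reachability & NLOGSPACE-complete & EXPTIME-complete & Uncomputable~\cite{MHC}\\
\hline
Safety & EXPTIME-complete & EXPTIME-complete & {\bf EXPTIME-complete}\\
\hline
\end{tabular}
\end{center}
\caption{Complexity of POMDP analysis. See~\cite{CDH} for the two qualitative columns. The entry in bold is Theorem~\ref{thm:safe}.}\label{tab}
\end{table}

\end{document}
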